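\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title[Calabi--Yau potentials from random points]
{Rates of convergence for Calabi--Yau potentials built from random points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider independent random points on a polarized complex manifold of dimension at least two. We prove that Berman's determinantal potentials of degree $k$ approximate the solution of the Calabi--Yau equation uniformly, with error at most $(\log k)^C/k$. The divisor through a single sample attains the same rate in $L^1$, which is optimal up to the logarithm. Both results follow from a quasi-polynomial bound for interpolation at random points with no oversampling.

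\medskip
\noindent{\em MSC-class:} 32Q25; 32W20; 60G55; 41A05
\end{abstract}

\maketitle

\section{Introduction and results}

We study how accurately the solution of the Calabi--Yau equation can be read off from a random sample of its right hand side. Let $M$ be a compact connected complex manifold of dimension $d$, let $L$ be an ample line bundle with a smooth Hermitian metric $h_0$, and let $\mu$ be a smooth positive volume form of total mass one. By Yau's theorem \cite{Y} there is a unique smooth function $\varphi$ with $\int\varphi\,d\mu=0$ such that the curvature form $\omega=c_1(L,h)$ of $h=h_0e^{-\varphi}$ is positive and
\begin{equation}\label{CY}
\omega^d=\Big(\int_M\omega^d\Big)\,\mu\,.
\end{equation}
We write $|\cdot|_0$ and $|\cdot|$ for the norms induced by $h_0$ and $h$ on tensor powers of $L$.

Set $H_k=H^0(M,L^k)$ and $N=\dim H_k$, so that $N$ has order $k^d$. Given a basis $e_1,\dots,e_N$ of $H_k$, write $\det(x_1,\dots,x_N)$ for the determinant of the matrix $(e_i(x_j))$. Let $x_2,\dots,x_N$ be independent points with law $\mu$ and define
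\begin{equation}\label{phik}
\varphi_k(x):=\frac1k\,\bbE\big[\log|\det(x,x_2,\dots,x_N)|_0^2\big]-c_k\,,
\end{equation}
where the constant $c_k$ makes $\int\varphi_k\,d\mu=0$. This formula does not involve $\varphi$.

The functions $\varphi_k$ were introduced by Berman \cite{B1}. For $\beta>0$ he recovered the solution of $\omega^d={\rm const}\cdot e^{\beta\varphi}\mu$ from the point process with density proportional to $|\det|_0^{2\beta/k}$; see \cite{B3} for a survey. Formula \eqref{phik} is the formal limit $\beta\to0$ of that construction. Berman conjectured that $\varphi_k\to\varphi$ in $L^1$ \cite[Section 6.1]{B1}, and related this to a zero-free property of the partition functions in \cite[Section 3]{B2}. His arguments rest on large deviations and compactness, and they give no error bound.

Our concern is the quantitative problem. We ask whether $\varphi_k$ converges uniformly and at what speed, and how much accuracy is lost when the expectation in \eqref{phik} is replaced by one sample.

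\subsection{Examples}
If the canonical bundle of $M$ is trivial and $\mu$ is proportional to $\Omega\wedge\bar\Omega$, with $\Omega$ a holomorphic volume form, then $\omega$ is the Ricci-flat metric in $c_1(L)$. This covers quartic surfaces and quintic threefolds, where $\det$ is a Vandermonde determinant of monomials.

If $M=\bbC P^d$, $L=\mathcal O(1)$ and $\mu$ is the Fubini--Study volume, then \eqref{CY} is solved explicitly. The results on a single sample remain non-trivial. For $d=2$ they describe the plane curve of degree $k$ through $k(k+3)/2$ random points.

The case $d=1$ is different. On the Riemann sphere $\log|\det(\cdot,x_2,\dots,x_N)|$ is, up to a constant, a sum of $k$ independent functions, so one sample has an error of order $k^{-1/2}$. The related ill-conditioning of random Vandermonde matrices in one variable is studied in \cite{TW}. From now on we assume $d\geq2$.

\subsection{Bergman measures}\label{berg}
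The proofs compare the sample with Bergman measures, and we collect here what is needed about them. Take a Hermitian holomorphic line bundle whose sections have no common zero, and a finite measure $\nu$ that defines an $L^2$ norm on these sections. Let $K$ be the reproducing kernel and put
\[
\beta(dx)=K(x,x)\,\nu(dx)\,,\qquad \pi(x,dy)=\frac{|K(x,y)|^2}{K(x,x)}\,\nu(dy)\,.
\]
The total mass of $\beta$ is the dimension $n$ of the space of sections. The Markov kernel $\pi$ describes a random walk with conductances $|K(x,y)|^2\nu(dx)\nu(dy)$, reversible with respect to $\beta$. If $\nu_t=e^{t\psi}\nu$ with $\psi$ bounded, differentiating the Gram matrix gives the Dirichlet form of this walk:
\begin{equation}\label{der}
\frac{d}{dt}\,\beta_t(F)=\int\psi\,(F-\pi_tF)\,d\beta_t=\int F\,(\psi-\pi_t\psi)\,d\beta_t\,.
\end{equation}
Suppose next that $\nu=\nu'+\nu''$ and that $\int|f|^2d\nu''\leq\tau\int|f|^2d\nu'$ for all sections $f$. Diagonalizing the two quadratic forms together, we find
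\begin{equation}\label{stab}
|\beta_\nu(F)-\beta_{\nu'}(F)|\leq2\tau n\|F\|_\infty\,.
\end{equation}
Finally, if $\nu$ has exactly $n$ points in its support, then $\beta$ gives mass one to each of them.

\subsection{Rates of convergence}

\begin{Th}\label{th1}
Let $d\geq2$. There is a constant $C$ such that for all large $k$
\[
\sup_M|\varphi_k-\varphi|\leq\frac{(\log k)^C}{k}\,.
\]
\end{Th}

For large $k$, the sections that vanish at $x_2,\dots,x_N$ almost surely form a line. Let $s_k$ be a generator, normalized by $\int\log|s_k|_0\,d\mu=0$.

\begin{Th}\label{th2}
Let $d\geq2$.

\smallskip\noindent
(i) For every $A>0$ there is $C$ such that, for all large $k$, with probability at least $1-k^{-A}$,
\begin{equation}\label{one}
\int_M\Big|\frac1k\log|s_k|_0^2-\varphi\Big|\,d\mu\leq\frac{(\log k)^C}{k}\,.
\end{equation}

\smallskip\noindent
(ii) There is $c>0$ such that, for all large $k$, the integral in \eqref{one} is at least $c/k$ when $s_k$ is replaced by any non-zero element of $H_k$.
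\end{Th}

By the Poincar\'e--Lelong formula, \eqref{one} implies that the current $k^{-1}[s_k=0]$ is within $O((\log k)^C/k)$ of $\omega$ on forms of bounded $C^2$ norm. Comparable accuracy is known for zeros of Gaussian random sections \cite{SZ,DS}, but the law of those sections is defined through the metric that they approximate. Donaldson's balanced metrics \cite{D} also approximate the solution of \eqref{CY}, see \cite{Ke}. They are fixed points of a nonlinear map, whereas $s_k$ solves one linear system.

\subsection{Bounds on interpolation constants}
Theorems \ref{th1} and \ref{th2}(i) are deduced from the following estimate. The norm in it is that of the unknown metric $h$.

\begin{Th}\label{th3}
Let $d\geq2$ and $A>0$. There is $C$ such that for all large $k$ and every fixed $x_1\in M$, with probability at least $1-k^{-A}$,
\[
\sup_M|f|\leq\exp\big((\log k)^C\big)\max_{1\leq i\leq N}|f(x_i)|\qquad\text{for all }f\in H_k\,.
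\]
\end{Th}

The number of points here equals the dimension. The usual stability results for random sampling, such as \cite{BG,CDL}, need of the order of $N\log N$ points. With exactly $N$ points good bounds are available for Fekete configurations \cite{BBW,LO}, whose definition involves the metric. We do not optimize $C$, and we do not know whether the factor in Theorem \ref{th3} can be taken polynomial in $k$.

The proof goes as follows. We attach to the sample a function $V$ that controls the growth of its Lagrange sections, with no prior bound on the oscillation of $V$. A dimension count shows that, if this oscillation is large, $V$ is close to a smooth function $U$ (Section \ref{pot}). A comparison of Bergman measures shows that the density of the sample is then close to $1+\Delta U$, in suitable units (Section \ref{comp}). Independent points in dimension $d\geq2$ are too evenly spread for this to be possible (Section \ref{end}). Three deterministic lemmas are proved in the appendix.

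\section{Comparison with a smooth weight}\label{comp}

Throughout, $A$ is fixed, $k$ is large and $\la=\log k$. Constants $c,C$ may depend on $M,L,\mu,A$. We set
\[
\e=\la^{-p},
\]
where $p$ is a large constant chosen in Section \ref{end}. We write $a\lesssim b$ if $a\leq\la^Cb$ for large $k$, with $C$ \emph{independent of $p$}. A quantity is \emph{negligible} if it is $O(k^{-n})$ for every $n$.

We rescale the geometry by $k$. Distances, balls $B(x,r)$ and derivatives refer to the K\"ahler metric in which $k\omega=\frac{i}{2\pi}\sum dz_j\wedge d\bar z_j$ at the centre of orthonormal coordinates. Thus $M$ has diameter of order $\sqrt k$. We use the measure $m=(k\omega)^d/d!$. By \eqref{CY} it is a multiple of $\mu$, and $m(M)=N(1+O(1/k))$. Let $\Delta$ be one quarter of the Laplace--Beltrami operator, let $P_t=e^{t\Delta}$, and let $q_t$ be the kernel of $P_t$ with respect to $m$.

Fix a very ample power $Q$ of $L$ and an inner product on $H^0(M,Q)$. Give $Q$ the metric for which every orthonormal basis satisfies $\sum_i|\sigma_i|^2=1$. Given $x$, choose the basis so that $\sigma_i(x)=0$ for $i\geq1$, and put
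\[
D(x,y)=1-|\sigma_0(y)|^2=\sum_{i\geq1}|\sigma_i(y)|^2\,.
\]
This is the squared chordal distance in the projective embedding. It is smooth and symmetric, and $kD$ is comparable to $\dist^2$. For $x_0\in M$ and $R\geq1$ define
\[
w=\big(1+kD(x_0,\cdot)/R^2\big)^{-d-1}\ \text{ if }R\leq\sqrt k\,,\qquad w=1\ \text{ otherwise},
\]
and $W=W_{x_0,R}=w/\int w\,dm$. Then $|\nabla^i\log W|\leq CR^{-i}$ for $1\leq i\leq3$. For $R\leq\sqrt k$, a \emph{test function at $(x_0,R)$} is a smooth real function $F$ with $|\nabla^iF|\leq R^{-i}W$ for $0\leq i\leq3$.

The Gaussian estimates on a compact manifold give, after scaling,
\begin{equation}\label{heat}
\begin{gathered}
|\nabla^iP_tG|\leq Ct^{-i/2}\|G\|_\infty\quad(i\leq3)\,,\qquad q_{R^2}(x_0,\cdot)\leq CW_{x_0,R}\,,\\
\int q_t(x,y)\dist(x,y)^2\,m(dy)\leq Ct\,.
\end{gathered}
\end{equation}
They also show that $c\,q_t(x_0,\cdot)$ is a test function at $(x_0,\sqrt t)$ for $1\leq t\leq k$.

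\subsection{Flat weights}
Let $\rho_{j,U}$ be the density with respect to $m$ of the Bergman measure of $L^k\otimes Q^j$ and $\nu=e^{-U}m$. Write $\rho_U=\rho_{0,U}$. The Tian--Catlin--Zelditch expansion holds uniformly over smooth compact families of positively curved metrics and volume forms \cite[Theorem 4.1.1]{MM}. Its first term gives
\begin{equation}\label{tcz}
\rho_{j,0}=1+O\big((1+|j|)/k\big)\,,\qquad|j|\leq ck\,.
\end{equation}
We call $U$ \emph{$\eta$--flat} if $|\nabla^2U|\leq\eta$ and $|\nabla^3U|\leq\eta^2$. Since $\nabla U$ vanishes somewhere, this implies $|\nabla U|\leq C\eta\sqrt k$ and $\osc U\leq C\eta k$. The next lemma is proved in the appendix.

\begin{Le}\label{berezin}
There is $C_0$ with the following property. Let $k^{-1/2}\leq\eta\leq\la^{-C_0}$, let $|j|\leq\eta k$ and let $U$ be $\eta$--flat. Then $|\rho_{j,U}-1|\lesssim\eta$, $\frac12\leq\rho_{j,U}\leq2$, and the associated Markov kernel satisfies, for all smooth $F$,
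\[
|\pi F-F-\Delta F|(x)\lesssim\sup_{B(x,\la^4)}\Big(\sqrt\eta\,|\nabla^2F|+|\nabla^3F|+\frac{|\nabla F|}{k}\Big)+k^{-10d}\|F\|_\infty\,.
\]
\end{Le}

By \eqref{der}, $\partial_t\log\rho_{tU}=\pi_tU-U$. Integrating over $t\in[0,1]$ and using the lemma with $F=U-\min U$, together with \eqref{tcz}, we obtain
\begin{equation}\label{lin}
|\rho_U-1-\Delta U|\lesssim\eta^{3/2}\,.
\end{equation}

\subsection{Arbitrary weights}
For a measure with atoms we have no description of $\pi$. Instead we bound the size of its steps by the effect of raising the degree. Let $\nu$ dominate a positive multiple of $m$, and let $K_j,\beta_j,\pi_j$ refer to $\nu$ and $L^k\otimes Q^j$, with $j\geq-ck$.

\begin{Le}\label{twist}
We have $\beta_{j+1}\geq\beta_j$. Moreover, for every test function $F$ at $(x_0,R)$,
\[
\int|\pi_jF-F|\,d\beta_j\leq\frac{Ck}{R^2}\,\big(\beta_{j+1}(W)-\beta_j(W)\big)\,,
\]
with $C$ independent of $\nu$ and $j$.
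\end{Le}

\begin{proof}
Fix $x$, take the basis $\sigma_i$ adapted to $x$, and put $a=K_j(x,x)$, $a'=K_{j+1}(x,x)$. Using a unit frame at $x$, view $u=K_j(\cdot,x)$ as a section, so that $\|u\|^2=|u(x)|=a$. Set
\[
\gamma(x)=\int|K_j(x,y)|^2D(x,y)\,\nu(dy)=\sum_{i\geq1}\|\sigma_iu\|^2\,.
\]
Then $\|\sigma_0u\|^2=a-\gamma(x)$. The component of $\sigma_0u$ along $K_{j+1}(\cdot,x)$ has squared norm $a^2/a'$. The orthogonal component $u'$ therefore satisfies
\[
\|u'\|^2+\gamma(x)=a-a^2/a'\leq a'-a\,.
\]
In particular $a'\geq a$. For $i\geq1$ the section $\sigma_iu$ vanishes at $x$, whence
\begin{equation}\label{first}
|\langle\sigma_iu,\sigma_0u\rangle|=|\langle\sigma_iu,u'\rangle|\leq a'-a\,.
\end{equation}

Since $Q$ is very ample, there are $c_i\in\bbC$ with $|c_i|\leq C\sqrt k\,W(x)/R$ such that the function $g={\rm Re}\sum_{i\geq1}c_i\,\sigma_i\bar\sigma_0$ has the same differential as $F$ at $x$. It satisfies $g(x)=0$, $|\nabla g|\leq CW(x)/R$ and $|\nabla^2g|\leq CW(x)/R^2$. Hence
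\[
|F(y)-F(x)-g(y)|\leq CkR^{-2}\big(W(x)+W(y)\big)D(x,y)\,.
\]
For $\dist(x,y)\leq R$ this is Taylor's formula, and otherwise one bounds the three terms separately. By \eqref{first}, $a\,|\pi_jg(x)|\leq CkR^{-2}W(x)(a'-a)$. We integrate over $x$. By the symmetry of $|K_j|^2D$, the remainder contributes at most $CkR^{-2}\int W\gamma\,d\nu$, and $\gamma\leq a'-a$.
\end{proof}

\begin{Pro}\label{compare}
Let $X\subset M$ have $N$ points, let $\la\leq T\leq\La$, and let $U$ be $\e$--flat with $0\leq U\leq\La$. Suppose that
\begin{equation}\label{samp}
\sup_M|f|^2e^{-U}\leq e^T\max_X|f|^2e^{-U}\qquad\text{for all }f\in H_k\,.
\end{equation}
Then, for every test function $F$ at $(x_0,R)$ with $\La/\e^2\leq R^2\leq k$,
\begin{equation}\label{cmp}
\Big|\sum_{y\in X}F(y)-\int F\,dm-\int U\Delta F\,dm\Big|\lesssim\frac{T+\sqrt\e\,\La}{R^2}\,.
\end{equation}
\end{Pro}

\begin{proof}
Writing $F=(F+2W)-2W$, we may assume that $F\geq W$ and that $F/C$ is a test function. Let $\Phi(t,j)=\beta_j(F)$ for the measure
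\[
\nu_t=e^{-U}\Big(m+e^t\sum_{y\in X}\delta_y\Big)\,,\qquad|t|\leq T':=T+(2d+2)\la\,.
\]
By \eqref{der} and Lemma \ref{twist}, $\Phi$ is non-decreasing in $j$ and
\[
|\partial_t\Phi(t,j)|\leq\alpha\big(\Phi(t,j+1)-\Phi(t,j)\big)\,,\qquad\alpha=Ck/R^2\,.
\]
Let $J_s$ be a Poisson process of rate $\alpha$. The last inequality says that both functions $s\mapsto\bbE\,\Phi(\pm(T'-s),j+J_s)$ are non-decreasing on $[0,2T']$. Put $J=\lceil20\alpha T'+\la^2\rceil$. The event $J_{2T'}>J$ has probability at most $e^{-\la^2}$, and $\Phi(t,j)\leq C(k+|j|)^d$. Therefore, up to negligible errors,
\begin{equation}\label{sand}
\Phi(-T',-J)\leq\Phi(T',0)\leq\Phi(-T',J)\,.
\end{equation}
Note that $J\leq\e k$ and $J/k\lesssim T/R^2$.

By \eqref{samp} and \eqref{stab}, $\Phi(T',0)=\sum_XF+O(1/k)$. By \eqref{stab} and the bound $\rho_{\pm J,U}\leq2$, we have $\Phi(-T',\pm J)=\int F\rho_{\pm J,U}\,dm+O(1/k)$. For $j=\pm J$, \eqref{der} applied to the measures $e^{-tU}m$ gives
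\[
\int F\rho_{j,U}\,dm=\int F\rho_{j,0}\,dm+\int_0^1\!\!\int U\,(\pi_tF-F)\,\rho_{j,tU}\,dm\,dt\,.
\]
The first term on the right is $\int F\,dm+O(J/k)$, by \eqref{tcz}. Since $R\geq1/\e$, Lemma \ref{berezin} shows that the second differs from $\int U\Delta F\,dm$ by an amount $\lesssim\sqrt\e\,\La/R^2$. Inserting these estimates in \eqref{sand} proves \eqref{cmp}.
\end{proof}

\section{The potential of the sample}\label{pot}

Fix $x_1$, and set $X'=\{x_2,\dots,x_N\}$ and $X=X'\cup\{x_1\}$. For large $k$ the section $\det(x_1,\cdot)$ is not identically zero, so almost surely $\det(x_1,\dots,x_N)\neq0$. For $y\in X$ let $f_y\in H_k$ be a \emph{Lagrange section}: it vanishes on $X\setminus\{y\}$ and $|f_y(y)|=1$. Put $r_0=k^{-A-d-1}$.

\subsection{Construction}
We need an inequality of the kind proved by Rump \cite{R}. A proof is in the appendix.

\begin{Le}\label{cycle}
Let $G$ be a complex square matrix such that $I-ZG$ is invertible for every diagonal matrix $Z$ with entries of modulus at most one. Then $|G_{i_1i_2}G_{i_2i_3}\cdots G_{i_ni_1}|\leq2^{n-1}$ for all distinct indices $i_1,\dots,i_n$.
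\end{Le}

\begin{Le}\label{potential}
With probability at least $1-\frac12k^{-A}$ there is a function $V:X'\to\mathbb R$ such that
\begin{equation}\label{V}
\sup_{B(y',r_0)}|f_y|^2\leq N^3e^{V(y')-V(y)}\qquad\text{for all }y,y'\in X'\,.
\end{equation}
\end{Le}

\begin{proof}
For $I\subset\{2,\dots,N\}$ call $z\in M^N$ an \emph{$I$--move} if $\dist(z_i,x_i)\leq r_0$ for $i\in I$ and $z_i=x_i$ for $i\notin I$. We first show that, with the stated probability,
\begin{equation}\label{steady}
|\det(z)|\leq e^{|I|}\,|\det(x_1,\dots,x_N)|\qquad\text{for all $I$ and all $I$--moves $z$.}
\end{equation}
Given $a\geq2$, let $\Theta_a(x)$ be the maximum of $e^{-|I|}|\det(z)|$ over all $I\not\ni a$ and all $I$--moves, with the $a$-th point replaced by $x$. This function does not depend on $x_a$. If \eqref{steady} fails, the overall maximum of $e^{-|I|}|\det(z)|$ is attained at some $I\neq\emptyset$, and for $a\in I$ we get
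\begin{equation}\label{jump}
\sup_{B(x_a,r_0)}\log\Theta_a\geq\log\Theta_a(x_a)+1\,.
\end{equation}

Now $\Theta_a$ is the maximum of the norms of a compact family of sections, not all zero. Thus $u=\frac2k\log\Theta_a$ is $\omega$--plurisubharmonic. In the unscaled metric it can be written as $u={\rm const}-\int g(\cdot,y)\,\nu(dy)$, where $g$ is the Green function and $\nu\geq0$ has bounded mass. The bounds $-C\leq g\leq C\dist^{2-2d}$ and $|\nabla g|\leq C\dist^{1-2d}$ give, for unscaled balls of radius $r\leq1$,
\[
\int\Big(g(x,y)-\inf_{B(x,r)}g(\cdot,y)\Big)\mu(dx)\leq Cr\,.
\]
Hence $\int(\sup_{B(x,r)}u-u(x))\,\mu(dx)\leq Cr$. We take $r=r_0/\sqrt k$. By Markov's inequality, \eqref{jump} has probability at most $C\sqrt k\,r_0$, and a union bound over $a$ gives \eqref{steady}.

Assume \eqref{steady}, choose $z_b$ within distance $r_0$ of $x_b$, and set $G_{ab}=f_{x_a}(z_b)/(2eN)$ for $a,b\geq2$, using unit frames. The principal minors of $(f_{x_a}(z_b))$ are, in modulus, the ratios of the determinants in \eqref{steady}. So the principal minors of $G$ of order $n$ are at most $(2N)^{-n}$, and $|\det(I-ZG)-1|\leq e^{1/2}-1<1$. Lemma \ref{cycle} applies.

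A cycle uses each $z_b$ at most once, so we may optimize over these points. It follows that the edge weights
\[
\log\Big(N^{-3}\sup_{B(y',r_0)}|f_y|^2\Big)\,,\qquad y,y'\in X',
\]
have non-positive sum along every directed cycle. Define $V(y')$ as the largest total weight of a path ending at $y'$, the empty path included. Then $V$ is finite and satisfies \eqref{V}.
\end{proof}

\subsection{Counting inequalities}
We introduce the parameters
\[
\kappa=\e^{5d+2}\,,\qquad\delta=\kappa^{11}\,,\qquad\ell=1/\delta\,.
\]
Partition $M$ into \emph{cells} of diameter at most $\ell$ and volume at least $c\,\ell^{2d}$, for instance the Voronoi cells of a net. Outside an event of negligible probability,
\begin{gather}
\big|\#(X'\cap\mathcal C)-m(\mathcal C)\big|\leq\delta\,m(\mathcal C)\qquad\text{for every cell }\mathcal C\,,\label{cells}\\
\Big|\sum_{y\in X}q_t(x,y)-1\Big|\leq\frac{\la^2}{t}\qquad\text{for all }x\in M,\ 1\leq t\leq k\,.\label{disc}
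\end{gather}
The first estimate is Chernoff's bound. In the second, the sum has mean $1+O(1/k+t^{-d})$, and its variance and its terms are $O(t^{-d})$. Bernstein's inequality and a net of polynomial size in $(x,t)$ bound the fluctuation by $o(\la^2t^{-d/2})$. This is where $d\geq2$ is needed.

In the rest of this section we assume \eqref{V} and \eqref{cells}. We normalize $\min V=0$, put $\La=\max V$, and suppose that
\begin{equation}\label{large}
\La\geq\delta^{-7}\,.
\end{equation}
Let $v(x)$ be the minimum of $V$ over the cell containing $x$. For $\ell\leq r\leq\sqrt\La$ let
\[
V_r(x)=\min\{V(y):\ y\in X',\ \dist(x,y)\leq r\}\,.
\]
Then $0\leq V_r\leq v\leq\La$. We call a smooth function $\Psi$ \emph{admissible} if
\[
|\nabla\Psi|\leq\sqrt\La\,,\qquad|\nabla^2\Psi|\leq\sqrt\e\,,\qquad|\nabla^3\Psi|\leq\delta^2\,.
\]
For such a function \eqref{lin} gives
\begin{equation}\label{lin2}
|\rho_\Psi-1-\Delta\Psi|\lesssim\|\nabla^2\Psi\|_\infty^{3/2}+\delta\,.
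\end{equation}

To pass from balls of radius $r_0$ to larger ones we use the following lemma, also proved in the appendix.

\begin{Le}\label{prop}
There is $C_1$ with the following property. Let $|\nabla^2\Psi|\leq1$, $r\geq1$ and $b\geq\la^{C_1}r^2$. If $f\in H_k$ satisfies $|f|^2\leq e^\Psi$ on $M$ and $|f|^2\leq e^{\Psi-b}$ on $B(y,r_0)$, then $|f|^2\leq N^{-4}e^\Psi$ on $B(y,r)$.
\end{Le}

Set $b(r)=\la^{C_1+1}r\sqrt\La$. The next estimate is a dimension count in the style of Landau \cite{La}. It takes the place of the comparison principle for the Monge--Amp\`ere operator.

\begin{Le}\label{hall}
Let $\Psi$ be admissible, $\ell\leq r\leq\sqrt\La$, $b=b(r)$ and $s\in\mathbb R$. Then
\begin{align}
\int_{\{V_r-\Psi\leq s\}}\rho_\Psi\,dm&\leq(1+2\delta)\,m\{v-\Psi\leq s+2b\}\,,\label{H1}\\
\int_{\{V_r-\Psi>s\}}\rho_\Psi\,dm&\geq(1-2\delta)\,m\{v-\Psi>s+2b\}\,.\label{H2}
\end{align}
Moreover,
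\begin{equation}\label{H3}
V_r\leq\Psi\ \text{ on }M\quad\Longrightarrow\quad V\leq\Psi+b\ \text{ on }X'\,.
\end{equation}
\end{Le}

\begin{proof}
Let $E=\{V_r-\Psi\leq s\}$ and $Y=\{y\in X':V(y)-\Psi(y)\leq s+b\}$. Take $f\in H_k$ of norm one in $L^2(e^{-\Psi}m)$ that vanishes on $Y\cup\{x_1\}$. Then $|f|^2\leq2e^\Psi$ everywhere.

If $x\in E$, there is $y'\in X'$ within distance $r$ of $x$ such that $V(y')\leq s+\Psi(y')+r\sqrt\La$. On $B(y',r_0)$, \eqref{V} gives
\[
|f|^2\leq\Big(\sum_{y\in X'\setminus Y}|f(y)|\,|f_y|\Big)^2\leq2N^5e^{V(y')-s-b}\leq e^{\Psi-b/2}\,.
\]
By Lemma \ref{prop}, $|f|^2e^{-\Psi}\leq2N^{-4}$ on $E$. Compute $\rho_\Psi$ in an orthonormal basis in which all but at most $\#Y+1$ elements vanish on $Y\cup\{x_1\}$. This yields
\begin{equation}\label{count}
\int_E\rho_\Psi\,dm\leq\#Y+1+\frac1N\,,\qquad\int_{M\setminus E}\rho_\Psi\,dm\geq\#(X'\setminus Y)-\frac1N\,,
\end{equation}
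the second inequality following from the first because $\int\rho_\Psi\,dm=N$. When $E=M$ we get $Y=X'$, which is \eqref{H3}.

On a cell, $\Psi$ varies by at most $b$. Hence every cell that meets $Y$ lies in $\{v-\Psi\leq s+2b\}$, and no cell that meets $\{v-\Psi>s+2b\}$ contains a point of $Y$. Now \eqref{H1} and \eqref{H2} follow from \eqref{count} and \eqref{cells}. The additive constants in \eqref{count} are absorbed, since cells have volume at least $2/\delta$ and $Y\neq\emptyset$ whenever $E\neq\emptyset$.
\end{proof}

\begin{Le}\label{barrier}
Let $\Psi$ be admissible, $a\geq\e\La$, $\sigma=\pm1$ and $\chi=e^{\sigma(v-\Psi)/a}$. Then
\[
-\sigma\int\chi\,\Delta\Psi\,dm\lesssim\big(\|\nabla^2\Psi\|_\infty^{3/2}+\delta\big)\int\chi\,dm\,.
\]
\end{Le}

\begin{proof}
Take $r=\ell$, so that $b/a\leq\delta$ by \eqref{large}. Since $V_\ell\leq v$, both \eqref{H1} and \eqref{H2} remain true with $v$ in place of $V_\ell$. Integrate the first against $e^{-s/a}ds$ and the second against $e^{s/a}ds$. This gives $-\sigma\int\chi(\rho_\Psi-1)\,dm\leq C\delta\int\chi\,dm$, and \eqref{lin2} concludes the proof.
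\end{proof}

\subsection{Smoothing the potential}
Lemma \ref{barrier} says that $v$ behaves like a harmonic function when it is tested against functions with small Hessian. As in Savin's theory of small perturbation solutions \cite{S}, this forces regularity. We give a direct argument.

\begin{Pro}\label{smooth}
Assume \eqref{V}, \eqref{cells} and \eqref{large}. There is an admissible, $\e$--flat function $U$ with $0\leq U\leq\La$ and $|\Delta U|\leq\e^3$, such that $|V-U|\lesssim\e^{1/8}\La$ on $X'$.
\end{Pro}

\begin{proof}
Put $t_0=\La/\e$, $R^2=\La/\kappa^7$ and $\bar v=P_{t_0}v$. Let $w,W$ be the weights at $(x_0,R)$, where $x_0$ is arbitrary. Every function $\Psi$ used below is admissible, by \eqref{heat}, \eqref{large} and the bounds on $\nabla^i\log W$. Integrals are taken with respect to $m$.

\smallskip\noindent
{\em Step 1: $v$ is close to $\bar v$ on average.} We claim that
\begin{equation}\label{mean}
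\int W\,|v-\bar v|\lesssim\kappa\La\,.
\end{equation}
Take $\Psi=\La\log W$ and $r=\kappa\sqrt\La$ in \eqref{H1}, and integrate against $e^{-s/\La}ds$. Since $|\rho_\Psi-1|\lesssim\kappa$ and $b(r)\lesssim\kappa\La$, we get $\int W(e^{-V_r/\La}-e^{-v/\La})\lesssim\kappa$. Therefore $\int W(v-V_r)\lesssim\kappa\La$.

If $\dist(x,y)\leq r/2$, then $W(x)$ and $W(y)$ are comparable and
\[
|v(x)-v(y)|\leq(v-V_r)(x)+(v-V_r)(y)\,.
\]
For $t_1=\kappa^3\La$, the kernel $q_{t_1}(x,\cdot)$ has mass $O(\kappa)$ outside $B(x,r/2)$. Hence
\begin{equation}\label{fine}
\int W\,|v-P_{t_1}v|\lesssim\kappa\La\,.
\end{equation}

It remains to bound $\cT v$, where $\cT=P_{t_1}-P_{t_0}$. Given a measurable $G$ with $|G|\leq1$, set
\[
a=\La/\kappa\,,\qquad\Psi_1=\kappa^4\int_{t_1}^{t_0}P_sG\,ds\,,\qquad\Psi=\Psi_1-a\log W\,.
\]
Then $\|\nabla^2\Psi\|_\infty\lesssim\kappa^4$ and $-\Delta\Psi=\kappa^4\cT G+O(\kappa^6)$. We apply Lemma \ref{barrier} with $\sigma=1$, for which
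\[
\chi=We^{(v-\Psi_1)/a}=W\big(1+v/a+O(\kappa^2)\big)\,.
\]
After division by $\kappa^4$ it gives
\begin{equation}\label{dual}
\int W\,\cT G+\frac1a\int Wv\,\cT G\lesssim\kappa^2\,.
\end{equation}
We have $|W(x)-W(y)|\leq C(W(x)+W(y))\dist(x,y)/R$. So for $t\leq t_0$
\[
\iint q_t(x,y)\,|W(x)-W(y)|\leq C\sqrt{t_0}/R\leq C\kappa^3\,.
\]
Thus the first term in \eqref{dual} is $O(\kappa^3)$, and $\|\cT(Wv)-W\cT v\|_1\leq C\kappa^3\La$. Taking the supremum over $G$ in \eqref{dual}, we find $\int W|\cT v|\lesssim\kappa\La$. With \eqref{fine} this proves \eqref{mean}.

\smallskip\noindent
{\em Step 2: two barriers.} Now let $r=\e\sqrt\La$ and $b=b(2r)$, so that $2\e\La\leq b\lesssim\e\La$. Define
\[
E_0=\{|v-\bar v|\geq\e\La\}\,,\qquad E_1=\{V_{2r}-\bar v\leq-3b\}\,.
\]
By \eqref{mean}, $\int_{E_0}w\lesssim(\kappa/\e)\int w$. To estimate $E_1$ take $\Psi=\bar v+\La\log w$. On $B(x_0,\e R)$ we have $\Psi\geq\bar v-\e\La$, so \eqref{H1} gives
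\[
m\big(E_1\cap B(x_0,\e R)\big)\leq C\,m\{v-\Psi\leq-\e\La\}\,.
\]
The last set lies in $E_0\cap\{w\geq1/e\}$, because $w\leq1$ and $v-\bar v\geq-\La$. It follows that $E_0\cup E_1$ occupies a fraction $\lesssim\kappa\,\e^{-2d-1}$ of every ball of radius $\e R$.

Consider the exceptional set
\[
E=\{V_r>\bar v+2\e\La\}\cup\{v<\bar v-4b\}\,.
\]
If $\dist(x,x')\leq r/2$, then $v(x')\geq V_r(x)$, $V_{2r}(x')\leq v(x)$ and $|\bar v(x)-\bar v(x')|\leq\e\La$. Hence $B(x,r/2)\subset E_0\cup E_1$ for every $x\in E$.

Let $Z$ be the neighbourhood of $E$ of radius $C\sqrt{t_0}$, with $C$ so large that $P_{t_0}1_Z\geq\frac12$ on $E$. By volume doubling, the fraction of any ball of radius $\e R$ occupied by $Z$ is $\lesssim(\sqrt{t_0}/r)^{2d}\kappa\,\e^{-2d-1}=\e$. Then \eqref{heat} and the semigroup property give
\begin{equation}\label{Z}
P_t1_Z\lesssim\e\qquad\text{for }t\geq R^2\,.
\end{equation}

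Put $G_\pm=v\pm2\La1_Z$. Considering separately points in $E$ and outside $E$, we see that $v\geq P_{t_0}G_--4b$ and $V_r\leq P_{t_0}G_++2\e\La$ everywhere. By \eqref{H3} the second bound passes to $V$, and hence to $v$. Thus
\begin{equation}\label{bar}
P_tG_--\xi\leq v\leq P_tG_++\xi
\end{equation}
holds with $t=t_0$ and $\xi\lesssim\e\La$.

\smallskip\noindent
{\em Step 3: enlarging $t$.} Suppose that \eqref{bar} holds for some functions with $|G_\pm|\leq3\La$ and for $t=\La/\eta$, where $\kappa^7\leq\eta\leq\e$. Let
\[
S=\La\eta^{-5/4}\,,\qquad\Psi_\pm=(1-S\Delta)^{-1}P_tG_\pm\,.
\]
The resolvent is a Markov operator commuting with $P_t$. So $|\Psi_\pm|\leq3\La$ and $|\nabla^2\Psi_\pm|\leq C\eta$. Also
\[
-S\Delta\Psi_+=P_tG_+-\Psi_+\geq v-\Psi_+-\xi\,.
\]
Lemma \ref{barrier}, with $\sigma=1$ and $a=\e\La$, yields
\[
\frac{\int\chi\,(v-\Psi_+)}{\int\chi}-\xi\lesssim S\eta^{3/2}=\eta^{1/4}\La\,.
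\]
By Jensen's inequality the quotient is at least $a\log(\int\chi/m(M))$. Restricting this integral to one cell bounds it below by $\sup(v-\Psi_+)-\ell\sqrt\La-Ca\la$. Hence $v-\Psi_+-\xi\lesssim\e^{1/4}\La$. The choice $\sigma=-1$ gives in the same way $\Psi_--v-\xi\lesssim\e^{1/4}\La$.

Since $|\Delta\Psi_\pm|\leq6\La/S$, for $t'=\La\eta^{-9/8}$ we have $|P_{t'}\Psi_\pm-\Psi_\pm|\leq6\eta^{1/8}\La$. Therefore \eqref{bar} holds with $(t',\Psi_\pm)$ in place of $(t,G_\pm)$, and $\xi$ has grown by an amount $\lesssim\e^{1/8}\La$.

This step replaces $\eta$ by $\eta^{9/8}$. After a number of steps depending only on $d$ we reach $t\geq R^2$. The barriers are then $P_t\cM(v\pm2\La1_Z)$, where $\cM$ is a Markov operator commuting with $P_t$. Define $U=P_t\cM v$. By \eqref{Z}, $|v-U|\lesssim\e^{1/8}\La$. This bounds $V-U$ from below, as $V\geq v$ on $X'$, and from above, by \eqref{H3} and $V_\ell\leq v$. The remaining properties of $U$ follow from \eqref{heat}.
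\end{proof}

\section{Proof of Theorems \ref{th1}, \ref{th2} and \ref{th3}}\label{end}

\subsection{Proof of Theorem \ref{th3}}
With probability at least $1-k^{-A}$ the estimates \eqref{V}, \eqref{cells} and \eqref{disc} hold. We work on this event, with $\min V=0$ and $\La=\max V$.

We first show that if $U$ is $\e$--flat and $|V-U|\leq\xi$ on $X'$, then
\begin{equation}\label{impl}
\text{\eqref{samp} holds with some }\ T\lesssim\xi+\ell^2\,.
\end{equation}
Fix $y\in X'$. Since $r_0|\nabla U|\leq1$, \eqref{V} bounds $|f_y|^2e^{U(y)-U}$ by $N^3e^{2\xi+1}$ on each ball $B(y',r_0)$, $y'\in X'$. Its maximum over $M$ cannot exceed this bound by a factor larger than $\exp(\la^{C_1}\ell^2)$. Otherwise Lemma \ref{prop}, with $r=\ell$, would make the function smaller than its maximum on every cell.

By Lemma \ref{berezin}, a multiple $u$ of the reproducing kernel at $x_1$ satisfies $|u|^2e^{-U}=1$ at $x_1$ and $|u|^2e^{-U}\leq4$ everywhere. Given $f\in H_k$, subtract the multiple of $u$ that agrees with $f$ at $x_1$, and expand the rest in the sections $f_y$, $y\in X'$. This proves \eqref{impl}.

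Suppose now that \eqref{large} holds, and let $U$ be given by Proposition \ref{smooth}. By \eqref{impl}, for $p$ large, Proposition \ref{compare} applies with some $T\lesssim\e^{1/8}\La$. Take $F=c\,q_t(x_0,\cdot)$ and use \eqref{disc}. We obtain
\begin{equation}\label{lap}
\|\Delta P_tU\|_\infty\lesssim\e^{1/8}\La/t
\end{equation}
for $\La/\e^2\leq t\leq k$. Since $\|\Delta P_tU\|_\infty\leq\e^3$ for all $t$, \eqref{lap} holds for $t\leq\La/\e^2$ as well. The Green function gives $\osc G\leq Ck\|\Delta G\|_\infty$ for any smooth $G$. Hence
\[
\osc U\leq2\int_0^k\|\Delta P_tU\|_\infty\,dt+Ck\|\Delta P_kU\|_\infty\lesssim\e^{1/8}\La\,.
\]
It follows that $\La=\osc V\leq\la^{C-p/8}\La$, with $C$ independent of $p$. We fix $p>8C$, large enough also for the earlier estimates, and reach a contradiction.

Thus $\La<\delta^{-7}$, which is a fixed power of $\la$. The theorem follows from \eqref{impl} with $U=0$ and $\xi=\La$. \qed

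\subsection{Proof of Theorem \ref{th1}}
We use the standard bound
\begin{equation}\label{psh}
\int(\sup u-u)^2\,d\mu\leq C\,,
\end{equation}
valid for all $\omega$--plurisubharmonic functions $u\not\equiv-\infty$, see \cite{GZ}. Define
\[
Y(x)=\log\sup_M|s_k|^2-\log|s_k(x)|^2\geq0\,.
\]
Since $s_k$ is a multiple of $\det(\cdot,x_2,\dots,x_N)$,
\[
\varphi_k(x)-\varphi(x)=-\frac1k\Big(\bbE\,Y(x)-\int\bbE\,Y\,d\mu\Big)\,.
\]
So it suffices to show that $\bbE\,Y(x)\lesssim1$ uniformly in $x$. Theorem \ref{th3}, with $x_1=x$ and $f=s_k$, shows that for every $A$ there is $C$ such that
\begin{equation}\label{tail}
\mathbb P\big(Y(x)>\la^C\big)\leq k^{-A}\,.
\end{equation}

To control the exceptional event we bound the second moment. Take the basis $e_i$ orthonormal in $L^2(m)$. Hadamard's inequality gives $|\det|^2\leq2^N$. On the other hand $\int|\det(x,\cdot)|^2\,dm^{\otimes(N-1)}=(N-1)!\,\rho_0(x)$, whence $\sup|\det(x,\cdot)|^2\geq e^{-CN}$.

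Let $g_i$ be the maximum of $\log|\det(x,x_2,\dots,x_i,\cdot)|^2$ over the last $N-i$ variables. As a function of $x_i$, $g_i/k$ is $\omega$--plurisubharmonic with supremum $g_{i-1}/k$. By \eqref{psh}, $\bbE(g_{i-1}-g_i)^2\leq Ck^2$. Summing over $i$ we find $(\bbE\,Y(x)^2)^{1/2}\leq CNk$. The claim follows from Schwarz' inequality and \eqref{tail} with $A=2d+2$. \qed

\subsection{Proof of Theorem \ref{th2}}
Use \eqref{tail} with $A+2$ in place of $A$. By Fubini's theorem and Markov's inequality, with probability at least $1-k^{-A}$ the set $\{Y>\la^C\}$ has $\mu$--measure at most $k^{-2}$. By \eqref{psh}, $\int Y^2d\mu\leq Ck^2$, so on this event $\int Y\,d\mu\leq\la^C+C$. Since $\frac1k\log|s_k|_0^2-\varphi=-\frac1k(Y-\int Y\,d\mu)$, part (i) follows.

For part (ii), let $0\neq f\in H_k$ and $u=\log|f|^2$. We must show that $\int|u|\,d\mu\geq c$. By the Poincar\'e--Lelong formula, $\Delta u+d$ is a fixed positive multiple of the area measure of the divisor of $f$. Fix a small constant $r$.

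If $B(x,r)$ contains no zero of $f$, a cutoff function $\zeta$ supported in this ball satisfies $|\int u\,\Delta\zeta\,dm|\geq cr^{2d}$. Otherwise Lelong's inequality gives the divisor area at least $cr^{2d-2}$ in $B(x,2r)$. A cutoff equal to one there and supported in $B(x,3r)$ then satisfies $\int u\,\Delta\zeta\,dm\geq cr^{2d-2}-Cr^{2d}$. In both cases $\int_{B(x,3r)}|u|\,dm$ is bounded below by a positive constant. Averaging over $x$ completes the proof. \qed

\appendix
\section{Three deterministic estimates}

\subsection{Proof of Lemma \ref{berezin}}
We use the method of peak sections; kernel bounds under similar hypotheses appear in \cite{Li}. Pointwise norms include the factor $e^{-U/2}$. The curvature of the weighted bundle is at least $k\omega/2$. By H\"ormander's estimate \cite[Appendix B]{MM}, every smooth section $g$ is therefore within $L^2$ distance $C\|\bar\partial g\|$ of a holomorphic one.

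Around a point $y$ choose holomorphic normal coordinates $z$, and a holomorphic frame of squared norm $e^{-\phi}$ with $\phi=|z|^2+O(\eta|z|^2+|z|^3/\sqrt k)$. Let $\gamma$ be the Gaussian probability measure with density proportional to $e^{-|z|^2}$. On $|z|\leq\la^4$ the density of $e^{-\phi}m$ with respect to $\gamma$ differs from $1$ by an amount $\lesssim\eta$.

Multiply the frame by a radial cutoff equal to one on $|z|\leq\la$ and supported in $|z|\leq2\la$. The result is within negligible $L^2$ distance of a holomorphic section $g_y$. By the submean inequality, $g_y$ is negligible at distance at least $4\la$ from $y$, and its coefficient at $y$ is $1$ up to a negligible error. Since $\|g_y\|^2-1\lesssim\eta$, we get $1-\rho_{j,U}(y)\lesssim\eta$. The mean value property also shows that, for a holomorphic section $f$ of norm one,
\begin{equation}\label{rep}
|f(y)|\leq|\langle f,g_y\rangle|+\la^C\eta\sup_{B(y,3\la)}|f|+\text{negligible}\,.
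\end{equation}

Let $u$ be the normalized reproducing kernel at $x$, so that $\pi(x,\cdot)=|u|^2m$. Let $\hat u$ be its coefficient in the frame at $x$; then $|\hat u(0)|^2=\rho_{j,U}(x)$. We have
\[
1\geq(1-\la^C\eta)\int_{|z|\leq\la}\big(|\hat u(0)|^2+|\hat u-\hat u(0)|^2\big)\,d\gamma\,.
\]
Together with the lower bound above, this gives $|\rho_{j,U}-1|\lesssim\eta$. It also shows that the total variation distance between $\pi(x,\cdot)$ and $\gamma$ is $\lesssim\sqrt\eta$. We choose $C_0$ so that the factors $\la^C\eta$ are at most $1/2$ and $\frac12\leq\rho_{j,U}\leq2$.

If $\dist(x,y)\geq4\la$, then $\langle u,g_y\rangle$ is negligible, by the reproducing property. Iterating \eqref{rep} about $\la^2$ times, we find that $u$ is negligible outside $B(x,\la^4/8)$. Hence $z_iu$, cut off between $|z|=\la^4/4$ and $|z|=\la^4/2$, is within negligible distance of a holomorphic section whose value at $x$ is negligible. Pairing with $u$ shows that $\int_{|z|\leq\la^4/2}z_i\,\pi(x,dz)$ is negligible.

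Finally, expand $F$ to second order on $|z|\leq\la^4/2$. The linear term has negligible mean, relative to $|\nabla F(x)|$. The quadratic term has mean $\Delta F(x)$ under $\gamma$, and passing from $\gamma$ to $\pi(x,\cdot)$ costs $\lesssim\sqrt\eta\,|\nabla^2F(x)|$. The third derivatives in the coordinates $z$ are bounded by $C(|\nabla^3F|+|\nabla^2F|/\sqrt k+|\nabla F|/k)$. These bounds give the lemma. \qed

\subsection{Proof of Lemma \ref{cycle}}
We argue by induction on $n$. The hypothesis gives $|G_{bb}|<1$ for every $b$, which is the case $n=1$. For $n\geq2$ let $a,b,c$ be consecutive indices of the cycle, with $a=c$ if $n=2$. For $|\zeta|=1$ set
\[
G^\zeta_{ij}=G_{ij}+\frac{\zeta\,G_{ib}G_{bj}}{1-\zeta G_{bb}}\,,\qquad i,j\neq b\,.
\]
By Schur's determinant formula, $G^\zeta$ satisfies the same hypothesis as $G$. By Jensen's formula, the mean of $\log|G^\zeta_{ij}|$ over the circle is
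\[
\log\max\big(|G_{ij}|,\,|G_{ib}G_{bj}-G_{ij}G_{bb}|\big)\,.
\]
This is at least $\log|G_{ij}|$, and also at least $\log(|G_{ib}G_{bj}|/2)$. We use the second bound for the edge $(a,c)$, and the first for the other edges of the cycle with $b$ removed. For some $\zeta$, the product of $G^\zeta$ along the shorter cycle is then at least half the original product in modulus. \qed

\subsection{Proof of Lemma \ref{prop}}
Suppose first that $r\leq c\sqrt k$. In normal coordinates at $y$ there is a holomorphic frame in which $|f|^2e^{-\Psi}=|\hat f|^2e^{-\phi}$, with $|\phi|\leq C|z|^2$ on $|z|\leq20r$. Thus $|\hat f|^2\leq e^{Cr^2}$ there, and $|\hat f|^2\leq Ce^{-b}$ on $|z|\leq r_0/2$. Since $\log(r/r_0)\leq C\la$, Hadamard's three circles theorem on complex lines through $y$ gives
\[
|f|^2e^{-\Psi}\leq\exp\big(Cr^2-cb/\la\big)\qquad\text{on }B(y,r)\,.
\]
For larger $r$ we apply this estimate repeatedly, along a chain of balls of radius $c\sqrt k$. A bounded number of such balls reaches any point of $M$. In both cases the claim follows if $C_1$ is large enough. \qed

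\end{document}
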